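\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Singular perturbations and flows into singular sets]{Uniform regularity for singularly perturbed systems \\ and harmonic map flows into singular sets}
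\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular perturbation, harmonic map flow, singular targets, monotonicity formulas, subanalytic sets}

\begin{abstract}
We consider bounded solutions of $\partial_t u-\Delta u=-\beta\nabla W(u)$, where $W\ge0$ is any real analytic, or merely Lipschitz and subanalytic, potential. We prove that solutions with small energy have a modulus of continuity $|\log r|^{-\gamma}$ that does not depend on $\beta$. No smoothness, curvature or non-degeneracy condition is imposed on the zero set of $W$, and an example shows that uniform H\"older bounds are false. For homogeneous potentials the smallness of the energy is not needed. As an application, we extend the existence and partial regularity theorem of Chen and Struwe for the harmonic map flow to every compact subanalytic target, on Euclidean domains of any dimension.
\end{abstract}
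\maketitle

\section{Introduction}

A classical way to constrain a map to a set $\cN$ is to add to its energy a large multiple of a potential that vanishes on $\cN$. This leads to the system
\begin{equation}\label{P}\tag{$P_\beta$}
\partial_tu-\Delta u=-\beta\nabla W(u),\qquad W\ge0,\quad \cN=\{W=0\},
\end{equation}
and the limit $\beta\to+\infty$ can be understood only through estimates that are uniform in $\beta$. The purpose of this paper is to prove such estimates with no hypothesis on the geometry of $\cN$.

Two situations have been studied in depth. In the first, $\cN$ is a smooth manifold along which $W$ is non-degenerate. This is the setting of Chen and Struwe \cite{CS}, and of the theory of Ginzburg--Landau functionals with a general vacuum manifold, see Contreras, Lamy and Rodiac \cite{CLR} and Canevari, Fu and Wang \cite{CFW}. In the second, $\cN$ is a union of coordinate subspaces and $W$ models competition. Uniform H\"older bounds for pairwise interactions are due to Caffarelli and Lin \cite{CL}, Noris, Tavares, Terracini and Verzini \cite{NTTV}, and Dancer, Wang and Zhang \cite{DWZ}. Minimizers with interactions of higher order were treated by Soave and Terracini \cite{ST}, Giaretto \cite{G}, and Giaretto and Soave \cite{GS}.

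The limit problem is the harmonic map flow into $\cN$. For singular targets of non-positive curvature it was solved by Mayer \cite{Ma}, and the regularity of the solution was recently proved by Lin, Segatti, Sire and Wang \cite{LSSW} and by Zhang and Zhu \cite{ZZ}. A real algebraic variety, however, has in general no curvature bound. It may have cusps, and then it is not even a Lipschitz retract of a neighborhood. To our knowledge, neither uniform estimates nor a partially regular flow were available for such targets.

\smallskip
\noindent\textbf{Notation.} Let $n\ge2$. For $z=(x,t)\in\R^n\times\R$ we set $\|z\|=\max(|x|,|t|^{1/2})$, and distances in space-time are measured in this way. We write
\[
Q_r(z)=B_r(x)\times(t-r^2,t],\qquad \cC_r(z)=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r=Q_r(0).
\]
Closed balls in the target are denoted by $B(p,R)$. The energy density is
\[
e=e_\beta(u)=\tfrac12|\nabla u|^2+\beta W(u).
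\]

We recall, in local form, the estimate for smooth targets (see \cite{CS,LW}).

\begin{theorem*}
Let $\cN$ be a smooth closed submanifold of $\R^N$. Let $W$ be smooth, equal to $\dist(\cdot,\cN)^2$ near $\cN$ and positive elsewhere. For every $M>0$ there are $\eps_0,C>0$, independent of $\beta$, such that any solution of \eqref{P} in $Q_1$ with $|u|\le M$ and $\int_{Q_1}e\le\eps_0$ satisfies $e\le C$ in $Q_{1/2}$.
\end{theorem*}

From now on $W\colon\R^N\to[0,\infty)$ is any locally Lipschitz function with subanalytic graph (see \cite{BM}). This includes all non-negative real analytic functions, and the squared distance to any compact subanalytic set. We denote by $\partial W(y)$ the convex hull of the limits of $\nabla W(y_i)$, where $y_i\to y$ are points of differentiability.

\begin{definition}
A solution of \eqref{P} in $Q_1$ is a bounded continuous map $u\colon Q_1\to\R^N$ such that $\partial_tu-\Delta u=-\beta\xi$ in the sense of distributions, where $\xi\in\partial W(u)$ almost everywhere.
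\end{definition}

For fixed $\beta$, linear theory gives $u_t,\nabla^2u\in L^p(Q_r)$ for all $p<\infty$ and $r<1$, and $u$ is Lipschitz in $Q_r$ for the parabolic distance. Our main result is the following.

\begin{theorem}\label{main}
For every $M>0$ there are $\gamma,\eps_0,C>0$, depending only on $n$, $W$ and $M$, such that for all $\beta>0$ every solution of \eqref{P} in $Q_1$ with $|u|\le M$ satisfies
\begin{equation}\label{osc}
\osc_{Q_{1/2}}u\le C\Big(\int_{Q_1}e_\beta(u)\Big)^{\gamma}.
\end{equation}
If moreover $\int_{Q_1}e_\beta(u)\le\eps_0$, then
\begin{equation}\label{mod}
|u(z)-u(z')|\le C\big|\log\|z-z'\|\big|^{-\gamma}\qquad\text{for all }z,z'\in Q_{1/4}.
\end{equation}
\end{theorem}

No minimality or stability is assumed. The statement appears to be new for time-independent solutions as well. For many potentials the condition on the energy can be dropped.

\begin{corollary}\label{cor}
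Suppose that there is a symmetric positive definite matrix $H$ such that $\xi\cdot Hy\ge W(y)$ for all $y$ and all $\xi\in\partial W(y)$. Then every solution of \eqref{P} in $Q_1$ with $|u|\le M$ satisfies \eqref{mod}, with constants independent of $\beta$.
\end{corollary}

This covers every sum of non-negative homogeneous polynomials of positive degrees, and so competition among any number of components, of any order. The logarithm cannot be avoided: for $W=(y_1^2+y_2^2-y_3^{2k})^2$, $k\ge2$, both results fail if $\gamma>1/(k-1)$ (Remark \ref{sharp}).

In the last section we apply Theorem \ref{main} to the harmonic map flow.

\begin{theorem}\label{flow}
Let $\cN\subset\R^N$ be compact and subanalytic, let $\Omega\subset\R^n$ be a bounded smooth domain, and let $u_0\in H^1(\Omega;\cN)$. There is a map $u\colon\Omega\times(0,\infty)\to\cN$, with initial and boundary values $u_0$, that has the following properties.
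\begin{enumerate}
\item For a.e.\ $t$, $\ \int_0^t\int_\Omega|u_t|^2+\frac12\int_\Omega|\nabla u(t)|^2\le\frac12\int_\Omega|\nabla u_0|^2$.
\item If $Y$ is a Lipschitz vector field on $\R^N$ whose flow maps $\cN$ into itself for positive times, and $0\le\zeta\in C_c^\infty(\Omega\times(0,\infty))$, then
\begin{equation}\label{weak}
\int \zeta\,u_t\cdot Y(u)+\nabla u:\nabla\big(\zeta\,Y(u)\big)\ge0 .
\end{equation}
\item There is a relatively closed set $\Sigma\subset\Omega\times(0,\infty)$, of locally finite $n$-dimensional parabolic Hausdorff measure, outside which $u$ is continuous, locally with modulus $C|\log r|^{-\gamma}$. Here $\gamma=\gamma(n,\cN)>0$.
\end{enumerate}
\end{theorem}

When $\cN$ is a closed manifold, \eqref{weak} applied to $\pm Y$ is the usual weak form of the flow. We do not address uniqueness or regularity at the boundary.

Let us comment on the proof and on its sources. The Bochner inequality used in \cite{CS} is not available. In its place we construct vector fields that are tangent to all the singular strata of the problem and expand distances. The construction relies on the Lipschitz stratifications of Mostowski \cite{Mo} and Parusi\'nski \cite{P88,P94}, and on resolution of singularities. Resolution was used earlier by Palamodov \cite{Pa} to find expanding fields adapted to an analytic potential, and Lipschitz contractions of subanalytic germs are due to Valette \cite{V}. Together with Struwe's monotonicity formula \cite{S}, our fields give an inequality of \L ojasiewicz type for the energy, which we integrate as in \cite{Si}.

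These fields are expanding only on small balls of the target. The main difficulty is to exclude that a solution leaves such a ball on a very thin set of codimension two. This calls for an analysis of necks, related to the energy identity for smooth targets of Lin and Rivi\`ere \cite{LR} and of Naber and Valtorta \cite{NV}. The recent preprint \cite{W21} also compares radial and angular energies with respect to a fixed plane, for smooth targets. We borrow the blow-up and slicing techniques of Lin \cite{L} and of Lin and Wang \cite{LW}, and the test function of Sacks and Uhlenbeck \cite{SU}. In our setting necks with arbitrarily small energy do exist (Remark \ref{sharp}). What we prove is that their energy is at least a fixed power of their size in the target.

\smallskip
\noindent\textbf{Structure of the paper.} Section \ref{s2} contains the construction of the vector fields. In Section \ref{s3} we collect the monotonicity formulas and combine them with these fields. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s4}, and Theorem \ref{flow} in Section \ref{s5}.

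\section{Vector fields tangent to a subanalytic set}\label{s2}

On a cone, the position field is tangent and expands all distances. In this section we find a substitute for it. Unless otherwise stated, constants depend only on $n$, $W$ and $M$.

Let $B=B(0,2M)\subset\R^N$, identified with $B\times\{0\}\subset\R^{N+1}$. Let $\Gamma$ be the graph of $W$ over $B$, and let $X=B\cup\Gamma$. We regard solutions as maps into $X$. After rescaling $u$, $W$ and $\beta$, we may assume that $X$ has diameter at most $1/2$.

By \cite[Theorem 1.4]{P94}, $X$ has a Lipschitz stratification compatible with $B$ and $\Gamma$. Thus there are compact subanalytic sets $\emptyset=X^{-1}\subset X^0\subset\dots\subset X^N=X$ such that each $S^j=X^j\setminus X^{j-1}$ is empty or a smooth $j$-manifold, and $B$ and $\Gamma$ are unions of components of the $S^j$. For $x\in S^j$ let $T_x=T_xS^j$, and let $\Pi_x$ be the orthogonal projection onto $T_x$. A field $Y$ is \emph{tangent} if $Y(x)\in T_x$ for all $x$, and $\|Y\|=\sup|Y|+\Lip Y$. We use the Lipschitz condition only in the following form \cite[Proposition 1.5]{P88}.
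\begin{itemize}
\item[(Ext)] If $X^{j-1}\subset K\subset X^j$ is compact, every Lipschitz tangent field $Y$ on $K$ has a tangent extension to $X$ of norm at most $C\|Y\|$.
\end{itemize}
Let $d_j=\dist(\cdot,X^j)$, with $d_j\equiv1$ if $X^j=\emptyset$, and let $\varrho(x)=d_{j-1}(x)$ for $x\in S^j$. Taking $K=X^{j-1}\cup\{x\}$, we see that
\begin{equation}\label{one}
\text{each $v\in T_x$ equals $Y(x)$ for a tangent field with }\|Y\|\le C|v|/\varrho(x).
\end{equation}
Hence, for all $x,y\in X$,
\begin{equation}\label{ver}
|\Pi_y^\perp\Pi_x|\le C|x-y|/\varrho(x).
\end{equation}
The same bound holds for $|\Pi_x-\Pi_y|$ if $x$ and $y$ lie in the same $S^j$.

\subsection{A logarithmic field}
Given $x\in X$ and $s\in(0,1)$, let $j$ be the index with $d_j(x)\le s<d_{j-1}(x)$. Let $x^j$ be a point of $X^j$ nearest to $x$, chosen in a Borel way. Then $x^j\in S^j$, and we set
\[
\Pi(x,s)=\Pi_{x^j},\qquad A(x,r)=\int_r^1\Pi(x,s)^\perp\,\frac{ds}{s},
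\]
with $A(x,r)=0$ for $r\ge1$. The matrix $A(x,r)$ is symmetric and non-increasing in $r$, and $0\le A(x,r)\le\log(1/r)$ for $r\le1$.

\begin{lemma}\label{lemA}
For $x,y\in X$ we have
\begin{align}
&|A(x,r)-A(y,r')|\le C+\log\tfrac Rr+\log\tfrac R{r'}&&\text{if }r,r',|x-y|\le R,\label{A1}\\
&|\Pi_y^\perp(A(x,r)-\log\tfrac1r)|\le C&&\text{if }|x-y|\le r\le1,\label{A2}\\
&A(x,r)=A(x,r')+\log\tfrac{r'}r\,\Pi_x^\perp&&\text{if }r\le r'\le\varrho(x).\label{A3}
\end{align}
\end{lemma}
\begin{proof}
Identity \eqref{A3} is immediate. With $j$ as above, put $\epsilon(s)=d_j(x)/s+s/d_{j-1}(x)$, so that $\int_0^1\epsilon(s)\,ds/s\le2(N+1)$. It suffices to show that, for $|x-y|\le r\le s$,
\[
|\Pi_y^\perp\Pi(x,s)|+|\Pi(x,s)-\Pi(y,s)|\le C(\epsilon(s)+r/s).
\]
We may assume $\epsilon(s)+r/s\le1/4$. Then $(y,s)$ has the same index $j$, the points $y$ and $y^j$ lie within $s$ of $x^j$, and $\varrho(x^j)\ge d_{j-1}(x)/2$. So \eqref{ver} applies.
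\end{proof}

\begin{proposition}\label{propV}
There is a bounded tangent field $V$ on $X$ such that
\begin{equation}\label{V}
\big|V(y)-V(x)-A(x,|x-y|)(y-x)\big|\le C|x-y|\qquad\text{for all }x\ne y\text{ in }X.
\end{equation}
\end{proposition}

We first treat finitely many points. Let $\mathsf L(v)=v\log(1/|v|)$, with $\mathsf L(0)=0$.

\begin{lemma}\label{fin}
For any $x_1,\dots,x_k\in X$ there are $v_i\in T_{x_i}$ such that $|v_i|\le C_k$ and $|v_i-v_l-\mathsf L(x_i-x_l)|\le C_k|x_i-x_l|$ for all $i,l$.
\end{lemma}
\begin{proof}
Fix a product $Z=S^{j_1}\times\dots\times S^{j_k}$. We use two theorems of Hironaka. By rectilinearization \cite[Theorem 0.2]{BM}, $Z$ is a finite union of sets $\phi(K\cap O)$, where $\phi$ is analytic on some $\R^m$, $K$ is compact, and $O$ is an open orthant with $\phi(O)\subset Z$. Consider those coordinates $g$ of the maps $(x_i-x_l)\circ\phi$ that do not vanish identically. By \cite[Theorem 4.4]{BM}, $K$ is covered by finitely many sets $\pi(K')$, where $K'\subset\R^m$ is compact, $\pi$ is analytic near $K'$, and every $g\circ\pi$ is a monomial times a nowhere vanishing analytic function.

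For $\Xi=\sum_a\mathsf L(w_a)\partial_{w_a}$ we then have $\Xi(g\circ\pi)=\mathsf L(g\circ\pi)+O(|g\circ\pi|)$ on $K'$. If $(x_1,\dots,x_k)=\phi(\pi(w))$ with $w\in K'$ and $\pi(w)\in O$, the vector $(v_1,\dots,v_k)=d(\phi\circ\pi)_w\Xi$ is tangent to $Z$. It has the required properties, because applying $\mathsf L$ to each coordinate of a vector $v$ gives $\mathsf L(v)+O(|v|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propV}]
We assume that $V$ is constructed on $X^{j-1}$ and extend it to $X^j$. When a point $x$ has a non-empty lower skeleton, let $\hat x$ be a nearest point of that skeleton. Then $|x-\hat x|=\varrho(x)$ and $x-\hat x\perp T_{\hat x}$. So the transpose of \eqref{A2} gives
\begin{equation}\label{normal}
A(x,\varrho(x))(x-\hat x)=\mathsf L(x-\hat x)+O(\varrho(x)).
\end{equation}

\emph{Step 1.} For $p\in S^j$ let $G_p(x)=V(\hat p)+A(p,\varrho(p))(x-\hat p)$. Take a Whitney partition of unity $\{\phi_i\}$ on $S^j$, with supports in balls $B(p_i,\varrho(p_i)/4)$ of bounded overlap and $\Lip\phi_i\le C/\varrho(p_i)$. Put $G=\sum\phi_iG_{p_i}$. If $x\in S^j$ and $|x-p|\le\varrho(p)/2$, then \eqref{A1} and \eqref{V} on $X^{j-1}$ show that $G_p(x)-G_x(x)=O(\varrho(x))$, and that the slopes of $G_p$ and $G_x$ differ by $O(1)$. Hence, for $x,x'\in S^j$ with $r=|x-x'|\le\varrho/8$, where $\varrho=\varrho(x)$,
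\begin{equation}\label{G}
G(x)=G_x(x)+O(\varrho),\qquad G(x')-G(x)=A(x,\varrho)(x'-x)+O(r).
\end{equation}
If $X^{j-1}=\emptyset$ we take $G=0$. In both cases we define $V(x)=\Pi_xG(x)$.

\emph{Step 2.} We claim that there are $v\in T_x$ and $v'\in T_{x'}$ such that
\begin{equation}\label{vv}
v'-v=\mathsf L(x'-x)+O(r),\qquad w:=G(x)-v=O(\varrho).
\end{equation}
If $X^{j-1}=\emptyset$, this is Lemma \ref{fin}. Otherwise let $x_0=x$ and $x_{i+1}=\hat x_i$, until a point $x_l$ with $\varrho(x_l)=1$ is reached. Lemma \ref{fin} gives vectors $v_0',v_0,\dots,v_l$ at $x',x_0,\dots,x_l$. For $i\ge1$ put $U_i=V(x_i)-v_i\in T_{x_i}$. By \eqref{V} and \eqref{normal} we have $|U_i-U_{i+1}|\le C\varrho(x_i)$, and $|U_l|\le C$.

We apply \eqref{one} successively at $x_l,\dots,x_1$, each time correcting the value at $x_i$ by $O(\varrho(x_i))$. This gives a tangent field $Y$ with $\|Y\|\le C$ and $Y(x_1)=U_1$. Set $v=v_0+Y(x)$ and $v'=v_0'+Y(x')$. Then $v=V(\hat x)+\mathsf L(x-\hat x)+O(\varrho)$, and \eqref{vv} follows from \eqref{normal} and \eqref{G}.

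\emph{Step 3.} By \eqref{G} and \eqref{vv},
\[
G(x')=v'+w+\big(A(x,\varrho)-\log\tfrac1r\big)(x'-x)+O(r).
\]
Using \eqref{A2} and $|\Pi_x-\Pi_{x'}|\le Cr/\varrho$, we obtain
\[
\Pi_{x'}^\perp G(x')-\Pi_x^\perp G(x)=-\log\tfrac\varrho r\,\Pi_x^\perp(x'-x)+O(r).
\]
Subtracting this from the second formula in \eqref{G} and using \eqref{A3}, we get \eqref{V} for the pair $x,x'$.

Finally let $x\in S^j$ and $y\in X^j$ with $r=|x-y|>\varrho(x)/8$. There is nothing to prove if $X^{j-1}=\emptyset$. Otherwise $V(x)=G(x)+O(\varrho(x))$ by \eqref{vv}, so $V(x)=V(\hat x)+A(x,r)(x-\hat x)+O(r)$ by \eqref{A1}. If $y\in S^j$, the analogous formula holds for $y$ with the same matrix. We conclude by \eqref{V} on $X^{j-1}$ and \eqref{A1}.
\end{proof}

The graph $\Gamma$ was included in $X$ for the sake of the next lemma.

\begin{lemma}\label{lemW}
Let $y$ be an interior point of $B$, let $\xi\in\partial W(y)$, and let $Y$ be a Lipschitz tangent field. Then
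\[
|\xi\cdot Y(y)|\le C\|Y\|W(y),\qquad \xi\cdot V(y)=\mathsf L(W(y))+O(W(y)).
\]
Moreover, a solution with $|u|\le M$ satisfies $\partial(W(u))=\xi\cdot\partial u$ a.e., for each first order derivative $\partial$ in space or time.
\end{lemma}
\begin{proof}
Let $\tilde y=(y,W(y))$ and $\nu=(-\xi,1)$. Every continuous tangent field $Z$ satisfies $\nu\cdot Z(\tilde y)=0$. Indeed, this is clear when $\xi=\nabla W(y)$, and it is preserved by limits and convex combinations. Since $Z(y)\in\R^N$, we get $\xi\cdot Z(y)=\nu\cdot(Z(\tilde y)-Z(y))$. This gives the first estimate. The second follows from \eqref{V} and \eqref{A2}, because $\tilde y-y\perp T_y$.

By \eqref{one} we also have $\nu\perp T_{\tilde y}$. The derivatives of the Sobolev map $(u,W(u))$ are a.e.\ tangent to the stratum containing its value, which proves the chain rule.
\end{proof}

\subsection{Localized fields}
We now modify $V$ so that it becomes small but keeps expanding.

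\begin{lemma}\label{lemVk}
For $\kappa\in(0,1/2]$ there is a tangent field $V_\kappa$ with $\|V_\kappa\|\le C\log\frac1\kappa$ and $|V-V_\kappa|\le C\kappa\log\frac1\kappa$.
\end{lemma}
\begin{proof}
Let $\Lambda=\log\frac1\kappa$. Suppose that $Y$ is tangent, $\|Y\|\le C\Lambda$, and $U=V-Y$ is $O(\Lambda\kappa)$ on $X^{j-1}$. By \eqref{V}, $|U(x)-U(y)|\le C\Lambda(|x-y|+\kappa)$. Take the inf-convolution of each coordinate of $U$ with $C\Lambda|\cdot|$, and multiply it by $\min(1,d_{j-1}/\kappa)$. This gives a map $\tilde U$ with $\Lip\tilde U\le C\Lambda$, $|\tilde U-U|\le C\Lambda\kappa$ and $|\tilde U|\le C\Lambda d_{j-1}$. By \eqref{ver}, the field $\Pi_x\tilde U(x)$ has norm at most $C\Lambda$ on $X^j$. We extend it by (Ext) and add it to $Y$. The new field is within $C\Lambda\kappa$ of $V$ on $X^j$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lemZ}
There are $K_0\ge2$ and $\alpha,\eta_0\in(0,1)$ with the following properties.
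\begin{enumerate}
\item[(i)] If $p\in X$ and $0<R\le(\varrho(p)/4)^{K_0}$, there is a continuous tangent field $Z$ such that $|Z(x)|\le C|x-p|$, $\ \xi\cdot Z\ge-CW$ in the interior of $B$, and
\[
(Z(x)-Z(y))\cdot(x-y)\ge\begin{cases}\frac12|x-y|^2&\text{if }x,y\in X\cap B(p,R),\\-C|x-y|^2&\text{for all }x,y\in X.\end{cases}
\]
\item[(ii)] If $y\in X$ and $\eta\le\eta_0$, there are $p$ and $R$ as in (i) such that $R\le\eta^\alpha$ and $B(y,\eta)\subset B(p,R/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The constants below do not depend on $K_0$. Let $\delta=R^{1/K_0}$ and $\Lambda=\log\frac1\delta$. By Lemma \ref{lemVk} and \eqref{one}, we can subtract from $V$ a tangent field of norm at most $C\Lambda$ and obtain a field $U$ with $U(p)=0$. Then $|U(x)|\le Cs(\Lambda+\log\frac1s)$, where $s=|x-p|$.

Let $\{e_i\}$ be an orthonormal basis of $T_p$, and let $Y_i$ be the fields given by \eqref{one} with $Y_i(p)=e_i$. Let $Y$ be the field $\sum_i((x-p)\cdot e_i)Y_i(x)$, cut off between $B(p,\delta)$ and $B(p,2\delta)$. Then $\|Y\|\le C$, and in $B(p,R)$
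\[
Y(x)-Y(y)=\Pi_p(x-y)+O(|x-y|R/\delta).
\]
We set $Z=gU+Y$, where $g(x)=1/|\log\min(|x-p|,R)|$. Note that $g\le1/(K_0\Lambda)$. The bound on $|Z|$ is clear, and the bound on $\xi\cdot Z$ follows from Lemma \ref{lemW}.

If $|x-p|\le|y-p|=s$, then $|g(x)-g(y)||U(x)|\le C|x-y|/K_0$. Hence
\[
\big(gU(x)-gU(y)\big)\cdot(x-y)\ge g(y)\,A(y,|x-y|)(x-y)\cdot(x-y)-\tfrac C{K_0}|x-y|^2 .
\]
This gives the global lower bound. If $s\le R$, Lemma \ref{lemA} gives
\[
A(y,|x-y|)\ge A(p,2s)-C\ge\log\tfrac\delta{2s}\,\Pi_p^\perp-C,
\]
and $g(y)\log\frac\delta{2s}\ge1-C/K_0$. Since $R/\delta\le4^{1-K_0}$, it suffices to take $K_0$ large.

(ii) Let $s_N=\eta$ and $s_{j-1}=s_j^{1/(2K_0)}$. Take the least $j\ge0$ with $d_j(y)\le s_j$, a point $p\in X^j$ nearest to $y$, and $R=4s_j$. For small $\eta$ we have $p\in S^j$ and $\varrho(p)\ge s_{j-1}/2$, and the conclusion follows.
\end{proof}

\section{Monotonicity formulas}\label{s3}

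In this section $u$ is a solution in $Q_1$ with $|u|\le M$ and $E=\int_{Q_1}e\le E_0$. Constants may depend on $E_0$, which equals $1$ except in the proof of Corollary \ref{cor}. We use variations in the domain first, and then variations in the target.

\subsection{Variations in the domain}
By Lemma \ref{lemW}, for each first order derivative $\partial$ we have, in the sense of distributions,
\begin{equation}\label{stress}
\partial e=\dv(\partial u\cdot\nabla u)-\partial u\cdot u_t .
\end{equation}
Fix $\varphi\in C_c^\infty(B_{9/10};[0,1])$ equal to $1$ on $B_{3/4}$. For $z=(x_0,t_0)\in Q_{5/8}$ and $\tau=t_0-t>0$, let
\[
\psi_z=\varphi^2(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau},\qquad \cD_z=(x-x_0)\cdot\nabla+2(t-t_0)\partial_t .
\]
With integrals taken at time $t_0-r^2$, we define
\[
\theta(z,r)=r+r^2\!\int e\,\psi_z,\qquad P(z,r)=r\,\partial_r\theta(z,r),\qquad m(z,r)=\int u\,\psi_z .
\]
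The next lemma is Struwe's formula \cite{S}, with some standard consequences.

\begin{lemma}\label{mono}
There is $r_0>0$ such that, for $z\in Q_{5/8}$ and $r\le r_0$ (a.e.\ $r$ where derivatives occur),
\begin{gather}
P\ge\frac{1-r}2\int|\cD_zu|^2\psi_z+2r^2\!\int\beta W(u)\psi_z+\frac r2,\label{M1}\\
\sup_{t_0-r^2\le t\le t_0}\int e\,\varphi^2e^{-|x-x_0|^2/r^2}+\int_{Q_r(z)}|u_t|^2\le Cr^{n-2}\theta,\label{M2}\\
|r\,\partial_rm|\le C\sqrt P,\qquad \int|u-m|^2\psi_z+r^{-n-2}\!\int_{Q_r(z)}|u-m|^2\le C\theta .\label{M3}
\end{gather}
Moreover, for all $r\le1/8$,
\begin{equation}\label{M4}
r^{-n}\int_{Q_r(z)}\big(e+r^2|u_t|^2\big)\le CE .
\end{equation}
\end{lemma}
\begin{proof}
Identity \eqref{stress} with $\partial=\partial_t$ gives $\int_{B_{9/10}}e\le CE$ at all times $t\ge-1/2$. With $\psi=\psi_z$, the full set of identities \eqref{stress} gives
\[
\frac d{dt}\int e\psi=-\int|u_t+\nabla\log\psi\cdot\nabla u|^2\psi+\int e\,(\partial_t+\Delta)\psi-\int\psi\,\nabla^2\log\psi\,(\nabla u,\nabla u).
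\]
In the first integral we separate the term containing $\nabla\varphi$, using $|v+v'|^2\ge(1-r)|v|^2-|v'|^2/r$. All terms with derivatives of $\varphi$ are then $O(Ee^{-c/r^2})$. This proves \eqref{M1}, and also $\theta-r\le CE$.

Next we test the identity for $\partial_te$ with $\varphi^2\exp(-|x-x_0|^2/(r^2+3\tau))$, for $0\le\tau\le r^2$. Young's inequality bounds the left side of \eqref{M2} by $Cr^{n-2}(\theta-r+Er)$. This gives \eqref{M2} and \eqref{M4}.

Finally, $r\partial_rm=\int\cD_zu\,\psi_z+O(e^{-c/r^2})$, which gives the first part of \eqref{M3}. The second part follows from the Gaussian Poincar\'e inequality for $\varphi^2u$ and from the bound on $u_t$.
\end{proof}

In particular $\theta$ is increasing in $r$. For $r'<r\le r_0$ and $z'\in Q_{r/4}(z)\cap Q_{5/8}$ we deduce
\begin{gather}
|m(z,r)-m(z,r')|^2\le C\,\theta(z,r)\log(r/r'),\label{drift}\\
\theta(z',r/4)+|m(z',r/4)-m(z,r)|^2\le C\,\theta(z,r).\label{near}
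\end{gather}
Estimate \eqref{M2} at radius $3r$ also controls the tail of the Gaussian integral in $\theta(z,r)$. We use this without comment when passing to the limit.

\subsection{Variations in the target}
Let $Z\colon B\to\R^N$ be continuous, and let $\mathsf B$ be a bounded Borel field of matrices. Suppose that $(Z(y')-Z(y''))\cdot(y'-y'')\ge\mathsf B(y)(y'-y'')\cdot(y'-y'')$ whenever $y',y''$ lie within a fixed distance of $y$. We test \eqref{P} with mollifications of $Z$ and pass to the limit. For Lipschitz $\zeta\ge0$ with compact support, and a.e.\ $t$, this gives
\begin{equation}\label{outer}
\int\zeta\big(\mathsf B(u)\nabla u:\nabla u+\beta\,\xi\cdot Z(u)\big)\le-\int Z(u)\cdot(\zeta u_t+\nabla\zeta\cdot\nabla u).
\end{equation}
For $\zeta=\psi_z$ the right side is $\frac1{2r^2}\int Z(u)\cdot\cD_zu\,\psi_z+O(e^{-c/r^2})$. For $Z=V$, by \eqref{V} and \eqref{A1}, we may take $\mathsf B=A(\cdot,\eta)-C$ with any $\eta>0$.

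\begin{lemma}\label{loj}
Let $p,R$ be as in Lemma \ref{lemZ}(i), and assume that $u(Q_1)\subset B(p,R/2)$. Then $\theta\le C|m-p|\sqrt P+CP$.
\end{lemma}
\begin{proof}
By \eqref{outer}, \eqref{M1} and \eqref{M3} we have $\theta\le C(|m-p|+\sqrt\theta)\sqrt P+CP$. We conclude by Young's inequality.
\end{proof}

Where its oscillation is small, $u$ is close to a harmonic function. The error is measured by the matrix $A$.

\begin{lemma}\label{harm}
Let $y,\eta,p,R$ be as in Lemma \ref{lemZ}(ii). For a.e.\ $t$ the following holds. If $u(\cdot,t)$ maps a ball $B_\ell\Subset B_1$ into $B(y,\eta)$, and $v$ is the harmonic function in $B_\ell$ with boundary values $\Pi_pu$, then
\[
\int_{B_\ell}|\nabla(u-v)|^2\le\frac C{\log(1/\eta)}\int_{B_\ell}\big(A(u,\eta)\nabla u:\nabla u+e\big)+C\ell^2\int_{B_\ell}|u_t|^2 .
\]
\end{lemma}
\begin{proof}
Since $\varrho(p)\ge\sqrt R$, Lemma \ref{lemA} gives
\[
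A(u,\eta)\ge A(p,R)-C\ge\tfrac\alpha2\log\tfrac1\eta\,\Pi_p^\perp-C .
\]
This controls $\Pi_p^\perp\nabla u$. Let $e_i,Y_i$ be as in the proof of Lemma \ref{lemZ}, so that $\|Y_i\|\le C/\sqrt R$ and $|Y_i(u)-e_i|\le C\sqrt R$. The function $f_i=(u-v)\cdot e_i\in H_0^1(B_\ell)$ satisfies $|f_i|\le R$ by the maximum principle. Testing \eqref{P} with $f_iY_i(u)$ and using Lemma \ref{lemW}, we get
\[
\int|\nabla f_i|^2\le C\sqrt R\int\big(|\nabla u||\nabla f_i|+e\big)+C\int|u_t||f_i| .
\]
We conclude by the inequalities of Poincar\'e and Young, since $R\le\eta^\alpha$.
\end{proof}

\section{Uniform regularity of the solutions}\label{s4}

We prove \eqref{osc} by induction on the strata, letting the solution approach strata of lower and lower dimension. The precise statement is the following.

\begin{proposition}\label{ind}
For each $j=0,\dots,N+1$ there are $a\in(0,1/2]$ and $K\ge1$ such that
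\begin{itemize}
\item[$(H_j)$] if $\delta\in(0,1/2]$, and $u$ is a solution in $Q_1$ with $|u|\le M$, $d_{j-1}(u)\ge\delta$ and $\int_{Q_1}e\le\eps\le\delta^K$, then $\osc_{Q_{1/2}}u\le\eps^a$.
\end{itemize}
\end{proposition}

Statement $(H_{N+1})$ is empty, because $d_N=0$. From now on we assume $(H_{j+1})$, and $a,K$ denote its constants. Consider a solution with $E\le1$ and
\begin{equation}\label{small}
u(Q_1)\subset B(p_0,2\kappa),\qquad p_0\in S^j,\qquad16\kappa\le(\varrho(p_0)/8)^{K_0},
\end{equation}
where $\kappa$ is small. For $z\in Q_{5/8}$ and $r\le\kappa$ put $d(z,r)=d_j(m(z,r))$. Then $d\le3\kappa$. We apply Lemma \ref{loj} with $R=16\kappa$ and with $p$ a point of $X^j$ nearest to $m$, and find
\begin{equation}\label{L}
\theta\le C\,d\,\sqrt P+CP .
\end{equation}
Given an exponent $b$, we say that such a pair $(z,r)$ is \emph{bad} if
\[
\theta(z,r)\le d(z,r)^b\qquad\text{and}\qquad d_j(u(z))<\tfrac12\,d(z,r).
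\]
At a bad pair the energy is very small, and yet $u(z)$ is much closer to $X^j$ than the mean of $u$ is. The core of the paper is the next result.

\begin{lemma}\label{nobad}
There are $b>\max(K,3/(a\alpha))$ and $\kappa_0>0$ such that, if \eqref{small} holds with $\kappa\le\kappa_0$, there is no bad pair with $z\in Q_{9/16}$.
\end{lemma}

The proof takes up the next three subsections. We fix $b>\max(K,3/(a\alpha))$; in particular $b>6$. We suppose that there are solutions $u_k$, with parameters $\beta_k$ and $\kappa_k\to0$, each having such a bad pair. We shall reach a contradiction if $b$ is large. \emph{The constants $C,c$ do not depend on $b$}, and $o(1)$ refers to $k\to\infty$. We pass to subsequences freely and often omit the index $k$.

\subsection{Choice of the blow-up sequence}
Let $J=\theta/d^b$. For a fixed solution, a bad pair satisfies $d/2\le|u(z)-m|\le C_ur$ and $\theta\ge r$. So $J$ has a positive lower bound on bad pairs. We replace a bad pair $(z,r)$ by a bad pair $(z',r')$ with $z'\in Q_r(z)$, $r'\le r/2$ and $J(z',r')<(1-\frac1k)J(z,r)$, as long as this is possible. The process stops at a bad pair $(z_k,r_k)$, and the center has moved by at most $2\kappa_k$. Put
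\[
\theta_k=\theta(z_k,r_k),\qquad\delta=d(z_k,r_k),\qquad T=\delta^2/\theta_k,\qquad\eta=\theta_k^{a/2}.
\]
Then $\delta\to0$, $\theta_k\le\delta^b$, $T\to\infty$ and $\eta^\alpha=o(\delta^{3/2})$.

By the pigeonhole principle there is $\bar r$ such that $\delta T\le\log(r_k/\bar r)\le2\delta T$ and $\theta(z_k,2\bar r)-\theta(z_k,\bar r)\le C\theta_k^2/\delta^3$. By \eqref{drift}, the point $m_k=m(z_k,\bar r)$ satisfies $d_j(m_k)=(1+o(1))\delta$. We rescale space-time so that $z_k=0$ and $\bar r=1$, keeping the same notation. The errors due to $\varphi$, and the additive term in $\theta$ at bounded radii, are now $o(\theta_k)$. With $\Psi=\psi_0\,1_{\{-4<t<-1\}}$, \eqref{M1} gives
\begin{equation}\label{pinch}
\int\Psi\,|\cD_0u|^2\le C\theta_k^2/\delta^3 .
\end{equation}

Let $R_k\to\infty$ slowly, with $R_k^n\le1/\delta$, and define
\[
\cS_k=\{z\in\overline{Q}_{R_k}:d_j(u(z))\le\delta/4\}.
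\]
By \eqref{near} and \eqref{drift}, for $z\in\overline Q_{R_k}$, $\lambda>0$ and $e^{-\lambda T}\le r\le1$,
\begin{equation}\label{upper}
\theta(z,r)\le C\theta_k,\qquad|d(z,r)-\delta|\le(C\sqrt\lambda+o(1))\delta .
\end{equation}
If moreover $z\in\cS_k$ and $\lambda$ is small, then either $(z,r)$ is bad or $J(z,r)>1$. In both cases $J(z,r)\ge(1-\frac1k)\theta_k/\delta^b$. Therefore
\begin{equation}\label{lower}
\theta(z,r)\ge(1-C\sqrt\lambda-o(1))^b\,\theta_k\qquad\text{for }z\in\cS_k,\quad e^{-\lambda T}\le r\le1 .
\end{equation}
We fix $\lambda_0=\lambda_0(b)\in(0,1)$ such that the right side is at least $0.9\,\theta_k$ for $\lambda=4\lambda_0$ and $k$ large.

Away from $\cS_k$ we can use the inductive assumption. By $(H_{j+1})$, \eqref{M2} and \eqref{upper}, for cylinders in a fixed bounded set and $k$ large,
\begin{equation}\label{reg}
Q_{2\ell}(z)\cap\cS_k=\emptyset\quad\Longrightarrow\quad\osc_{Q_\ell(z)}u\le C\theta_k^a\le\eta/2 .
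\end{equation}
If $\ell$ is fixed, \eqref{M3} and \eqref{drift} then give $|u-m_k|\le\eta$ in $Q_\ell(z)$.

\subsection{The limit measure}
Put $w=u/\sqrt{\theta_k}$ and $e_k=e/\theta_k$. By \eqref{M2} we may assume that $e_k\,dz$ converges weakly to a measure $\mu$ on $\{t<0\}$.

\begin{lemma}\label{plane}
There is a subspace $L\subset\R^n$ of dimension $n-2$ such that $\mu$ is $4\pi$ times the Lebesgue measure on $L\times(-\infty,0)$. If $\nabla_L$ is the gradient along $L$, then
\[
\omega_k:=|\nabla_Lw|^2+|w_t|^2+\frac{\beta W(u)}{\theta_k}+\frac{e_k}{\log(1/\eta)}\longrightarrow0\quad\text{in }L^1_{\rm loc}(\{t<0\}).
\]
\end{lemma}
\begin{proof}
Let $\cS$ be the Kuratowski limit of $\cS_k$. Since $d_j(u(0))<\delta/2$ and $\eta=o(\delta)$, \eqref{reg} shows that $0\in\cS$.

Let $\cS_k\ni z'_k\to z=(x_0,t_0)$. For $R$ large, we compare $\theta(z_k',R)$ with the value of $\theta(0,\cdot)$ computed on the same time slice. The two kernels differ by at most $C_zR^{1-n}e^{-|x|^2/9R^2}$. So \eqref{M2} gives $\theta(z_k',R)\le(1+C_z/R)\theta_k$. Together with \eqref{lower}, this shows that $\theta(z'_k,r)/\theta_k\to1$ for every $r>0$. By \eqref{M1},
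\[
|\cD_zw|^2+\beta W(u)/\theta_k\to0\quad\text{in }L^1_{\rm loc}(\{t<t_0\}).
\]
From \eqref{stress} we compute
\[
(\cD_z+2)e=\dv(\cD_zu\cdot\nabla u)-\cD_zu\cdot u_t+2\beta W(u).
\]
Hence $(\cD_z+2)\mu=0$ in $\{t<t_0\}$, and in particular $(\cD_0+2)\mu=0$ in $\{t<0\}$. So in $\{t<t_0\}$ the measure $\mu$ is annihilated by $x_0\cdot\nabla+2t_0\partial_t$, and by the commutator of this field with $\cD_0$, which is $x_0\cdot\nabla+4t_0\partial_t$. By dilation invariance we conclude that
\begin{equation}\label{inv}
x_0\cdot\nabla\mu=0,\qquad t_0\,\partial_t\mu=0\qquad\text{in }\{t<0\},\ \text{for all }(x_0,t_0)\in\cS .
\end{equation}

We claim that $\mu(\cS\cap\{t<0\})>0$. Otherwise, by \eqref{reg}, the integral of $\Psi e_k$ over $\{|u-m_k|>\eta\}$ tends to zero. Let $Z$ be the field that Lemma \ref{lemZ} associates with $B(m_k,\eta)$. By \eqref{outer}, \eqref{M3} and \eqref{pinch},
\[
\int\Psi e_k\le C\eta^\alpha\delta^{-3/2}+o(1)=o(1).
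\]
This contradicts $\theta(0,r)/\theta_k\to1$.

By the claim and \eqref{inv}, $\mu=\mu_0\otimes dt$. The measure $\mu_0$ is homogeneous of degree $n-2$. It is invariant along the span $L$ of the spatial projection of $\cS$, and $\mu_0(L)>0$. Hence $\dim L=n-2$. The cross-section of $\mu_0$ is then a dilation invariant Radon measure on $\R^2$, so it is a Dirac mass. Its weight is $4\pi$, because $\theta(0,r)/\theta_k\to1$.

It follows that $\theta(z,r)/\theta_k\to1$ for all $r>0$ and all $z\in L\times(-\infty,0]$. So $\cD_zw\to0$ as above for all these $z$, and taking differences we get $\omega_k\to0$.
\end{proof}

We now write $z=(x^\perp,y)$, with $x^\perp\in L^\perp=\R^2$ and $y\in L\times\R$. Parabolic balls in $L\times\R$ are denoted by $I(y,\ell)$; their measure is $c\ell^n$. Decreasing $R_k$, we may assume that $\sup_{\cS_k}|x^\perp|\to0$.

\subsection{The energy in the necks}
Let $\rho=\dist(\cdot,\cS_k)$, and let
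\[
h_k=\frac{A(u,\eta)\nabla w:\nabla w}{\log(1/\eta)}\le2e_k .
\]
Suppose that $\ell\le1$, and that $\cC_{4\ell}(z)$ lies in a fixed compact subset of $\{t<0\}$ and does not meet $\cS_k$. By \eqref{reg} and Lemma \ref{harm} there is $v$, harmonic in space, with
\begin{equation}\label{approx}
\int_{\cC_\ell(z)}|\nabla(w-v)|^2\le C\int_{\cC_\ell(z)}(h_k+\omega_k).
\end{equation}
By Helly's theorem we may assume that, for every $\lambda>0$, the weak limits
\[
\cE_\lambda=\lim_k\,1_{\{\rho>e^{-\lambda T}\}}\,e_k\,dz,\qquad\cH_\lambda=\lim_k\,1_{\{\rho>e^{-\lambda T}\}}\,h_k\,dz
\]
exist. They are measures on $L\times(-\infty,0)$ with bounded densities. They increase with $\lambda$, and so they depend continuously on $\lambda$ outside a countable set. We compare them in two incompatible ways. First, variations in the target show that $\cH$ is a small part of $\cE$.

\begin{lemma}\label{hid}
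For $\lambda\le\lambda_0$ we have $\int\Psi\,d\cH_{2\lambda}\le\frac Cb\int\Psi\,d\cE_{4\lambda}$, where $\varphi$ is replaced by $1$ in $\Psi$.
\end{lemma}
\begin{proof}
Let $e^{-4\lambda T}\le\ell\le1$. By \eqref{lower}, \eqref{upper} and \eqref{M2}, we have $\int_{Q_{C\ell}(z)}e_k\ge c\ell^n$ for every $z\in\cS_k$. A packing argument gives $|\{\rho\le\ell\}|\le CR_k^n\ell^2$. Let $\chi$ be equal to $0$ for $\rho\le e^{-4\lambda T}$, equal to $1$ for $\rho\ge e^{-2\lambda T}$, and affine in $\log\rho$ in between. Then
\[
\int|\nabla\chi|^2\le\frac{CR_k^n}{\lambda T}\le\frac{C\theta_k}{\lambda\delta^3}.
\]
We apply \eqref{outer} with $\zeta=\Psi\chi$ and $Z=V-V_{\delta^2}$. By Lemmas \ref{lemW} and \ref{lemVk},
\[
\int\Psi\chi\,A(u,\eta)\nabla u:\nabla u\le C\log\tfrac1\delta\Big(\int\Psi\chi\,e+\delta^2\!\int\Psi\big(|\cD_0u|+|\nabla\chi||\nabla u|\big)\Big)+o(\theta_k).
\]
By \eqref{pinch} and the bound on $\nabla\chi$, the term with $\delta^2$ is at most $C\theta_k\sqrt{\delta/\lambda}$. We divide by $\theta_k\log\frac1\eta$ and use $\log\frac1\eta\ge\frac{ab}2\log\frac1\delta$.
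\end{proof}

On the other hand, the monotonicity formula shows that $\cH$ is a definite part of $\cE$. The reason is that the drop of $\theta$ across a neck is at most the energy of the neck, and at least twice its radial energy.

\begin{lemma}\label{neck}
For all $\lambda\le\lambda_0$ we have $\cE_{2\lambda}\ge c\lambda\,dy$. For all but countably many $\lambda\le\lambda_0$ we have $\cE_\lambda\le C\,\cH_{2\lambda}$.
\end{lemma}
\begin{proof}
Fix $I=I(y_0,\ell_0)$, with $\ell_0\le1/10$ and $5I\Subset\{t<0\}$. Fix $\lambda<\lambda_1<\lambda_2<2\lambda$, and put $s_i=e^{-\lambda_iT}$ for $i=1,2$. We shall prove that
\begin{equation}\label{goal}
\cE_{\lambda_2}(I)\ge c\lambda|I|,\qquad\cE_\lambda(I)\le\tfrac59\,\cE_{\lambda_2}(I)+C\,\cH_{2\lambda}(3I).
\end{equation}
The lemma follows by letting $\lambda_2\downarrow\lambda$ in the second inequality and differentiating the measures.

\emph{Step 1: good slices.} Let $F(y)=\int\chi_0\,e_k\,dx^\perp$, where $\chi_0(x^\perp)$ is a smooth cut-off equal to $1$ for $|x^\perp|\le1$ and to $0$ for $|x^\perp|\ge2$. By \eqref{stress} and Lemma \ref{plane}, the full gradient of $F$ has the form $\dv g+f$, with $f,g\to0$ in $L^1_{\rm loc}$. Allard's strong constancy lemma \cite{A} states that a sequence of non-negative functions with this property, bounded in $L^1_{\rm loc}$, is precompact in $L^1_{\rm loc}$. Hence $F\to4\pi$ in $L^1(5I)$.

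By the maximal inequality there are sets $\cG\subset2I$, with $|2I\setminus\cG|\to0$, such that
\[
\sup_{y\in\cG}\ \sup_{\ell\le\ell_0}\ \ell^{-n}\int_{I(y,\ell)}\Big(|F-4\pi|+\int\chi_0\,\omega_k\,dx^\perp\Big)\longrightarrow0 .
\]
Let $y_k\in\cG$, $x_k^\perp\to0$ and $e^{-3\lambda T}\le\ell_k\to0$. Rescale $e_k\,dz$ around $(x_k^\perp,y_k)$ at scale $\ell_k$, dividing by $\ell_k^n$. By the last display and \eqref{stress}, every limit has the form $\sigma\otimes dy$, with $\sigma(\R^2)\le4\pi$. By \eqref{lower}, used at radii that are small multiples of $\ell_k$,
\begin{equation}\label{atom}
\sigma(\{x^\perp\})\ge3.6\,\pi\quad\text{if $(x^\perp,y)$ is a limit point of the rescaled sets $\cS_k$.}
\end{equation}
There cannot be two such atoms. Consequently, uniformly for $y\in\cG$ and $(x_i^\perp,y_i)\in\cS_k$,
\begin{equation}\label{cone}
|x_1^\perp-x_2^\perp|\le o(1)\big(\|y_1-y\|+\|y_2-y\|+s_2\big).
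\end{equation}
Indeed, if this failed we could rescale at scale $\ell_k=|x_1^\perp-x_2^\perp|$ and find two atoms.

For $y\in\cG$ choose measurably a point $(\mathbf c(y),\hat y)\in\cS_k$ that minimizes $\|\hat y-y\|$. Let
\[
\cA=\{y\in\cG:\|\hat y-y\|\le s_2\}.
\]
On the slice over $y\in\cA$ we use polar coordinates $(s,\vartheta)$ centered at $\mathbf c(y)$. By \eqref{cone}, we have $s/2\le\rho\le2s$ whenever $s\ge s_2$.

\emph{Step 2: the remaining slices.} We claim that
\begin{equation}\label{holes}
|2I\setminus\cA|\le C\,\cH_{2\lambda}(3I)+o(1).
\end{equation}
Let $y\in\cG\setminus\cA$, $z=(\mathbf c(y),y)$ and $\ell=\frac14\min(\|\hat y-y\|,\ell_0)$. Then \eqref{approx} applies, and $\rho>e^{-2\lambda T}$ in $\cC_\ell(z)$. Along any sequence of such cylinders, after rescaling, a definite amount of $|\nabla w|^2$ concentrates on $\{x^\perp=\mathbf c(y)\}\cap\cC_{\ell/2}(z)$. This follows from \eqref{atom} if $\ell\to0$, and from Lemma \ref{plane} otherwise. But $|\nabla v|^2$ cannot concentrate there, because $v$ is harmonic in space and has energy at most $C\ell^n$. So $\int_{\cC_\ell(z)}(h_k+\omega_k)\ge c\ell^n$ for $k$ large, uniformly in $y$. Vitali's lemma for the balls $I(y,\ell)$ gives \eqref{holes}.

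\emph{Step 3: the angular energy.} Cover $\{s_2/2\le\rho\le2\ell_0,\ y\in I\}$ by cylinders $\cC_{\ell_i/2}(z_i)$, with $\ell_i=\rho(z_i)/8$, such that the $\cC_{\ell_i}(z_i)$ have bounded overlap. Let $\{\phi_i\}$ be an associated Whitney partition of unity, and let $v_i$ be given by \eqref{approx}. In this region $\Delta_\perp w=\dv_\perp g+f$, where
\[
g=\sum\phi_i\nabla_\perp(w-v_i),\qquad f=-\sum\big(\nabla_\perp\phi_i\cdot\nabla_\perp(w-v_i)+\phi_i\Delta_Lv_i\big).
\]
Interior estimates give $\ell_i^2\int\phi_i|\Delta_Lv_i|^2\le C\int_{\cC_{\ell_i}(z_i)}|\nabla_Lv_i|^2$. Hence, by \eqref{approx},
\[
\int\big(|g|^2+\rho^2|f|^2\big)\le C\,\cH_{2\lambda}(3I)+o(1).
\]
On a slice over $y\in\cA\cap I$ let $\bar w(s)$ be the mean of $w$ on circles. We test the equation with $\zeta^2(w-\bar w)$. Here $\zeta(s)$ grows from $0$ to $1$ on $[s_2,s_1]$, affinely in $\log s$, and returns to $0$ on $[\ell_0/2,\ell_0]$. The Poincar\'e inequality on circles yields
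\[
\int\zeta^2|\nabla_\perp(w-\bar w)|^2\le C\int_{\{\zeta>0\}}\big(|g|^2+s^2|f|^2+s^2|\zeta'|^2|\nabla w|^2\big).
\]
After integration in $y$ the last term is $o(1)$. Indeed $s|\zeta'|\to0$ on $[s_2,s_1]$, and the energy tends to zero on $\{\ell_0/2\le s\le\ell_0\}$. Therefore
\begin{equation}\label{ang}
\int_{\cA\cap I}\int_{\{s_1\le s\le\ell_0/2\}}s^{-2}|\partial_\vartheta w|^2\le C\,\cH_{2\lambda}(3I)+o(1).
\end{equation}

\emph{Step 4: the drop of $\theta$ from above.} Choose $\epsilon_k\to0$ so slowly that $|x^\perp|\le\epsilon_k/2$ on $\cS_k$, and that the integral of $e_k$ over $\{\epsilon_k/2\le|x^\perp|\le2\}\times2I$ tends to zero. Let $I^+=I(y_0,\ell_0+\sqrt{\epsilon_k})$. For $y\in\cA$ let $z(y)=(\mathbf c(y),y)$ and
\[
D(y)=\big(\theta(z(y),1)-\theta(z(y),s_1)\big)/\theta_k .
\]
By Lemma \ref{plane}, $\theta(z(y),1)/\theta_k\to1$ uniformly. Put $F_*=\int\chi_0\,1_{\{\rho>s_2\}}e_k\,dx^\perp$.

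Fix $\Lambda>1$. By \eqref{cone}, a point $(x^\perp,y')$ with $\rho\le s_2$ and $\|y'-y\|\le\Lambda s_1$ satisfies $|x^\perp-\mathbf c(y)|=o(s_1)$. We average $\theta(z(y),r)$ over $r\in[s_1/2,s_1]$, keeping only the contribution of these points. This gives
\[
\frac{\theta(z(y),s_1)}{\theta_k}\ge\frac{1-o(1)}{4\pi}\,\big(\mathsf k*(F-F_*)\big)(y).
\]
Here $\mathsf k\ge0$ is a kernel on $L\times\R$ supported in $I(0,\Lambda s_1)$. Its mass is at most $1$, does not depend on $k$, and tends to $1$ as $\Lambda\to\infty$. We integrate in $y$, and let $k\to\infty$ and then $\Lambda\to\infty$. We obtain
\begin{equation}\label{dropup}
4\pi\int_{\cA\cap I^+}D\le\cE_{\lambda_2}(I)+o(1).
\end{equation}

By \eqref{L} and \eqref{upper}, for $r\in[s_1,1]$ we have $P(z(y),r)\ge c\,\theta_k/T$ as long as $\theta(z(y),r)\ge\theta_k/2$. So $D\ge c\lambda$ on $\cA$. On $\cG\setminus\cA$ we have $F_*=F$. Together with \eqref{dropup}, these two facts prove the first inequality in \eqref{goal}.

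\emph{Step 5: the drop of $\theta$ from below.} By \eqref{M1},
\begin{equation}\label{dropint}
D(y)\ge(1-o(1))\int_{\{s_1^2<\tau<1\}}|\cD_{z(y)}w|^2\,\frac{\psi_{z(y)}}{4\tau}\,dz',
\end{equation}
where $\tau$ is the time elapsed from $z'$ to $z(y)$. Let $\Lambda$ be large and $\nu$ small, both depending only on $n$. Let $\cA'$ be the set of $y'\in\cA\cap I$ such that $|I(y',\ell)\setminus\cA|\le\nu\ell^n$ for all $\ell\le\ell_0$. By the maximal inequality, $|I\setminus\cA'|\le C|2I\setminus\cA|$.

Fix $z'=(x^\perp,y')$, with $y'\in\cA'$ and $\Lambda s_1\le s\le\epsilon_k$. Consider the points $y\in\cA$ with $s/\Lambda<\sqrt\tau<\Lambda s$ and $\|y-y'\|\le\Lambda^2s$. They lie in $I^+$, and $|\mathbf c(y)-\mathbf c(y')|=o(s)$ by \eqref{cone}. So, at $z'$,
\[
|\cD_{z(y)}w|^2\ge s^2\big(0.99\,|\partial_sw|^2-o(1)e_k-C\omega_k\big).
\]
The heat kernel of $L$ has mass one, and
\[
\int_0^\infty\frac{s^2}{4\tau}\,\frac{e^{-s^2/4\tau}}{4\pi\tau}\,d\tau=\frac1{4\pi}.
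\]
We choose first $\Lambda$ and then $\nu$ so that the integral of $s^2\psi_{z(y)}(z')/4\tau$ over these points $y$ lies between $0.95/4\pi$ and $1$, for $k$ large. We integrate \eqref{dropint} in $y$ and use Fubini's theorem and \eqref{dropup}. This gives
\begin{equation}\label{rad}
0.9\int_{\cA'}\int_{\{\Lambda s_1\le s\le\epsilon_k\}}|\partial_sw|^2\le\cE_{\lambda_2}(I)+o(1).
\end{equation}

We can now estimate $\cE_\lambda(I)$. Since $F\to4\pi$ in $L^1$, the slices over $I\setminus\cA'$ contribute at most $C\cH_{2\lambda}(3I)$, by \eqref{holes}. Over $\cA'$, the set $\{\rho>e^{-\lambda T}\}$ is contained in $\{s\ge\Lambda s_1\}$, and the region $\{s>\epsilon_k\}$ contributes nothing in the limit. In the remaining region,
\[
e_k\le\tfrac12|\partial_sw|^2+\tfrac12s^{-2}|\partial_\vartheta w|^2+\omega_k .
\]
So \eqref{ang} and \eqref{rad} give the second inequality in \eqref{goal}.
\end{proof}

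\begin{proof}[Proof of Lemma \ref{nobad}]
Let $\Phi(\lambda)=\int\Psi\,d\cE_\lambda<\infty$. By Lemmas \ref{hid} and \ref{neck}, $\Phi(\lambda)\le\frac Cb\Phi(4\lambda)$ for all but countably many $\lambda\le\lambda_0$, with $C$ independent of $b$. If $b\ge8C$, it follows that $\Phi(4^{-i}\lambda)\le8^{-i}\Phi(\lambda)$ for a suitable $\lambda$ and all $i$. This contradicts the lower bound $\Phi(4^{-i}\lambda)\ge c\,4^{-i}\lambda$ of Lemma \ref{neck}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{ind}]
We deduce $(H_j)$ from $(H_{j+1})$. Let $d_{j-1}(u)\ge\delta$. Take $\kappa=\delta^{K_1}$, with $K_1$ so large that $\kappa\le\kappa_0$ and $16\kappa\le(\delta/16)^{K_0}$; we may decrease $\kappa_0$ if needed. Let $E\le\eps\le\kappa^K$. From now on constants may depend on $b$.

\emph{Step 1.} We show that $\osc_{Q_1}u\le\kappa$ implies $\osc_{Q_{1/2}}u\le C\eps^{1/(2b)}$. If $d_j(u)\ge\kappa$ in $Q_1$, this follows from $(H_{j+1})$. Otherwise \eqref{small} holds.

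Let $z\in Q_{1/2}$. We have $\theta(z,\eps)\le C\eps$, because $\theta-r\le CE$. Let $r_1$ be the largest $r\le\eps$ with $\theta(z,r)\le d(z,r)^{2b}$. If there is none, we set $r_1=0$ and $m(z,0)=u(z)$. On $(r_1,\eps)$, inequality \eqref{L} gives $\sqrt P\ge c\,\theta^{1-1/(2b)}$. So by \eqref{M3} we have $|r\partial_rm|\le C\theta^{1/(2b)-1}P$, and integration yields
\[
|m(z,\eps)-m(z,r_1)|\le C\eps^{1/(2b)} .
\]
If $r_1>0$, put $d=d(z,r_1)$. By \eqref{near}, every $z'\in Q_{r_1/4}(z)$ satisfies $d(z',r_1/4)\ge d/2$ and $\theta(z',r_1/4)\le(d/2)^b$. By Lemma \ref{nobad}, $d_j(u)\ge d/4$ in $Q_{r_1/4}(z)$. Then $(H_{j+1})$ and \eqref{M3} give $|u(z)-m(z,r_1)|\le C\eps^a$.

In both cases $|u(z)-m(z,\eps)|\le C\eps^{1/(2b)}$. By \eqref{M3}, \eqref{M4} and the Poincar\'e inequality on dyadic cylinders, $m(\cdot,\eps)$ oscillates by at most $C\sqrt\eps\log\frac1\eps$ in $Q_{1/2}$. This proves the assertion.

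\emph{Step 2.} We remove the assumption on the oscillation. Let $l(z)=\frac58-\|z\|$. Let $\sigma$ be the largest number in $(0,1/8]$ such that the oscillation of $u$ on $Q_{\sigma l(z)}(z)$ is at most $\kappa$, for every $z\in Q_{5/8}$. It exists by uniform continuity.

Suppose that $\eps$ is below a large power of $\delta$. By Step 1 and \eqref{M4}, the oscillation on each $Q_{\sigma l(z)/2}(z)$ is at most $C\eps^{1/(2b)}$. Chaining a bounded number of these cylinders, we see that the oscillation on each $Q_{2\sigma l(z)}(z)$ is at most $C\eps^{1/(2b)}\le\kappa$. Hence $\sigma=1/8$, and $\osc_{Q_{1/2}}u\le C\eps^{1/(2b)}\le\eps^{1/(4b)}$. This is $(H_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Since $d_{-1}\equiv1$, statement $(H_0)$ gives \eqref{osc} when the energy is small. For larger energy \eqref{osc} is trivial.

If $E\le\eps_0$, then \eqref{osc} and Lemma \ref{lemZ}(ii) show that $u(Q_{1/2})$ lies in a ball $B(p,R/2)$ as in Lemma \ref{loj}. We rescale $Q_{1/2}$ to $Q_1$ and obtain $P\ge c\,\theta^2$. Hence $\theta(z,r)\le C/|\log r|$. By \eqref{M2}, and by \eqref{osc} applied in $Q_r(z)$, we get \eqref{mod}.

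Under the assumption of the corollary, testing \eqref{P} with $\zeta^2Hu$, where $\zeta$ is a cut-off, gives $\int_{Q_{1/2}}e\le C$. After the same rescaling, the proof of Lemma \ref{loj} with $Z(y)=Hy$ gives $P\ge c\,\theta^2$ again, and we conclude as before.
\end{proof}

\begin{remark}\label{sharp}
Let $W=(y_1^2+y_2^2-y_3^{2k})^2$, with $k\ge2$. Corollary \ref{cor} applies with $H=\mathrm{diag}(k,k,1)$. Fix $h_0>0$. In the unit disc, minimize $\int e_\beta$ among the maps $(f(s)e^{i\vartheta},h(s))$ with $h(1)=h_0$ and $f(1)=h_0^k$. By truncation we can take $0\le h\le h_0$ and $0\le f\le h_0^k$, and by symmetry the minimizers solve \eqref{P}. Their weak limits as $\beta\to\infty$ satisfy $f=h^k$ and minimize the left side of
\[
\pi\int_0^1\Big((1+k^2h^{2k-2})h'^2+\frac{h^{2k}}{s^2}\Big)s\,ds\ \ge\ 2\pi\int_0^{h_0}q^k\sqrt{1+k^2q^{2k-2}}\,dq .
\]
Equality holds exactly when $sh'\sqrt{1+k^2h^{2k-2}}=h^k$. In that case
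\[
h(s)\sim\big((k-1)|\log s|\big)^{-1/(k-1)}\qquad\text{as }s\to0 .
\]
The energy tends to zero with $h_0$. After adding $n-2$ dummy variables, we see that \eqref{mod} fails for $\gamma>1/(k-1)$ in every dimension. In particular there is no uniform H\"older bound.
\end{remark}

\section{The harmonic map flow}\label{s5}

We finally prove Theorem \ref{flow}, following the penalization scheme of \cite{CS}. Uniform continuity alone does not allow us to pass to the limit in the equation. The field $V$ will give the strong convergence of the gradients.

Let $W=\dist(\cdot,\cN)^2$ and $M=1+\max_\cN|y|$. The gradients of the mollifications of $W$ are Lipschitz and point outwards on $\{|y|\ge M\}$. We solve the corresponding systems with data $u_0$, and let the mollification parameter tend to zero. Since $\partial W$ is upper semicontinuous and has convex values, we obtain solutions $u_\beta$ of \eqref{P} with $|u_\beta|\le M$ and
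\[
\int_0^t\!\int_\Omega|\partial_tu_\beta|^2+\int_\Omega e_\beta(u_\beta(t))\le\frac12\int_\Omega|\nabla u_0|^2 .
\]
Along a sequence $\beta\to\infty$, the maps $u_\beta$ converge weakly to a map $u$ with values in $\cN$, which has data $u_0$ and satisfies (1). We may also assume that $e_\beta(u_\beta)\,dz\rightharpoonup\mu$. For a small $\eps_1>0$, let
\[
\Sigma=\big\{z:\ \mu(\overline{\cC_r(z)})\ge\eps_1r^n\ \text{ whenever }\ \overline{\cC_r(z)}\subset\Omega\times(0,\infty)\big\}.
\]
This set is relatively closed. For all small $r$, each compact part of it is covered by $O(r^{-n})$ cylinders of radius $r$. Near any point outside $\Sigma$, Theorem \ref{main} applies to $u_\beta$ for $\beta$ large. So $u_\beta\to u$ locally uniformly outside $\Sigma$, and (3) holds.

\begin{lemma}\label{strong}
Locally outside $\Sigma$, we have $\nabla u_\beta\to\nabla u$ in $L^2$ and $\beta W(u_\beta)\to0$ in $L^1$.
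\end{lemma}
\begin{proof}
We use the normalization of Section \ref{s2}. Let $U$ be open and relatively compact in the complement of $\Sigma$. By \eqref{outer} with $Z=V$, and by Lemma \ref{lemW},
\[
\int_UA(u_\beta,\eta)\nabla u_\beta:\nabla u_\beta+\beta W(u_\beta)\log\frac1{W(u_\beta)}\le C_U,
\]
uniformly in $\beta$ and $\eta$. Since $W(u_\beta)\to0$ uniformly in $U$, the second assertion follows.

Fix $U'\Subset U$ and $\eta\le\eta_0$. Cover $U'$ by finitely many cylinders $\cC_{\ell/2}(z_i)$ such that the $\cC_\ell(z_i)\Subset U$ have bounded overlap. We take $\ell\le\eta$ so small that $u_\beta(\cC_\ell(z_i))\subset B(u(z_i),\eta)$ for $\beta$ large. Lemma \ref{harm} gives functions $v_{i,\beta}$, harmonic in space, such that
\[
\sum_i\int_{\cC_\ell(z_i)}|\nabla(u_\beta-v_{i,\beta})|^2\le\frac{C_U}{\log(1/\eta)} .
\]
The boundary values of $v_{i,\beta}$ converge uniformly, so $\nabla v_{i,\beta}$ converges uniformly in $\cC_{\ell/2}(z_i)$. Since $\eta$ is arbitrary, $\nabla u_\beta$ is a Cauchy sequence in $L^2(U')$.
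\end{proof}

\begin{proof}[End of the proof of Theorem \ref{flow}]
Let $Y$ be as in (2), and let $\phi_s$ be its flow. For $s\ge0$ we have $W\circ\phi_s\le e^{2s\Lip Y}W$. Hence $\xi\cdot Y(y)\le2\Lip(Y)W(y)$ for all $\xi\in\partial W(y)$. So the left side of \eqref{weak}, computed on $u_\beta$, is at least $-C\int\zeta\beta W(u_\beta)$. Moreover $\nabla(Y(u_\beta))\rightharpoonup\nabla(Y(u))$ in $L^2_{\rm loc}$. By Lemma \ref{strong}, \eqref{weak} holds for every Lipschitz $\zeta\ge0$ whose support is compact and does not meet $\Sigma$.

For a general $\zeta$, the covering property of $\Sigma$ provides Lipschitz functions $0\le\chi_r\le1$, equal to $1$ near $\Sigma\cap\operatorname{supp}\zeta$, with $\int|\nabla\chi_r|^2\le C$ and $|\operatorname{supp}\chi_r|\le Cr^2$. We apply \eqref{weak} to $(1-\chi_r)\zeta$ and let $r\to0$. The term containing $\nabla\chi_r$ is bounded by $C\|\nabla u\|_{L^2(\operatorname{supp}\chi_r)}$, which tends to zero. The other terms converge by dominated convergence.
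\end{proof}

\end{document}
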